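\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\co}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fD}{\mathfrak D}
\newcommand{\N}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\title[Nonvanishing of twists of $p$-power conductor]{Nonvanishing of twists of $p$-power conductor over cubic, quartic and sextic fields}
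\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a complex cubic field or a totally imaginary field of degree $4$ or $6$, and let $p$ be any prime. We prove that a tempered cuspidal representation of $\GL_2$ over $K$ has infinitely many twists of $p$-power order, ramified only above $p$, with nonzero central $L$-value. In degree $4$ the temperedness assumption is not needed. It follows that the $p$-adic $L$-function of an ordinary modular elliptic curve over $K$ is nonzero on every branch. In the cubic case, the analytic rank of such a curve is bounded in all but finitely many $\Z_p$-extensions of $K$. Earlier results of this type for general forms required $K$ to have finitely many units. The proof evaluates a first moment over the characters of the maximal $\Z_p^d$-extension, using a twisting formula for root numbers and a sieve bound for Hecke eigenvalues. We also treat adjoint lifts to $\GL_3$ over $\Q$ and over imaginary quadratic fields.
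\end{abstract}

\maketitle

\section{Introduction and statement of results}

A $p$-adic $L$-function is assembled from the critical values of a complex $L$-function twisted by characters of $p$-power conductor. When the only critical point is the centre, as happens for an elliptic curve, nothing in the construction prevents all of these values from being zero. To show that the $p$-adic $L$-function is not identically zero is then a problem in analytic number theory.

Over $\Q$ this problem was solved by Rohrlich \cite{Roh84b}. He averaged over Galois conjugate characters and found that $L(E,\chi,1)\neq0$ for all but finitely many $\chi$ of $p$-power conductor, where $E/\Q$ is an elliptic curve with good reduction at $p$. Together with the work of Kato \cite{Kat04}, this shows that the rank of $E$ is bounded in the cyclotomic $\Z_p$-extension, as Mazur \cite{Maz72} had predicted. See \cite{Roh84a,Roh91} for related work.

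Over a general number field $K$, much is known if the ramification of $\chi$ is left free. Rohrlich \cite{Roh89} showed that every cuspidal representation $\pi$ of $\GL_2(\A_K)$ has infinitely many twists with $L(\frac12,\pi\otimes\chi)\neq0$, and Friedberg and Hoffstein \cite{FH95} treated quadratic twists. Over $\Q$, nonvanishing twists were found for $\GL_3$ by Luo \cite{Luo05} and for $\GL_4$ by Radziwi\l\l{} and Yang \cite{RY23}. All of these arguments let the ramified primes vary. In \cite{Roh89}, for instance, the moduli are constructed so that the units of $K$ have small image, which makes the ray class groups large.

Less is known when $\chi$ may ramify only above a given prime $p$. If there is a critical point to the right of the centre, one can use the nonvanishing there, as in \cite{DJR20,Eis20}, but this excludes elliptic curves. If $K$ is a CM field and $\pi$ is the base change of a Hilbert modular form, one can use ring class characters and CM points; see Cornut and Vatsal \cite{CV07} and Van Order \cite{VO14}. For general cohomological $\pi$, the closest work is that of Kwon and Sun \cite{KwS18} and Xu \cite{Xu26}, who extend Rohrlich's theorem to characters ramified at a single prime of degree one. Such characters are infinite in number only if $K$ is $\Q$ or imaginary quadratic, because a unit of infinite order generates an open subgroup of $\Z_p^\times$. To our knowledge, the problem has not been solved for all modular elliptic curves over any field with infinitely many units.

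In this paper we solve it for three infinite classes of such fields. Let $K$ have degree $n=r_1+2r_2$, let $\widetilde K$ be the compositum of its $\Z_p$-extensions, and put
\[
\Gamma=\Gal(\widetilde K/K)\cong\Z_p^d,\qquad r_2+1\le d\le n .
\]
Characters of $\Gamma$ will always have finite order. We view them as Hecke characters; they have $p$-power order and are unramified outside $p$. Let $\fD$ be the part of the different of $K$ above $p$. We call $\pi$ \emph{tempered} if it is tempered at every finite place. Our main result is the following.

\begin{thm}\label{thm:main}
Let $K$ be a cubic field with one real place, or a totally imaginary field of degree $4$ or $6$. Let $p$ be a prime and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A_K)$. If $K$ has degree $3$ or $6$, assume that $\pi$ is tempered. Then for every sufficiently large $k$ there is a character $\chi$ of $\Gamma$, of conductor $p^k\fD^{-1}$, such that
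\[
L(\tfrac12,\pi\otimes\chi)\neq0 .
\]
\end{thm}

There is no condition on the splitting of $p$, on the class number, or on the level of $\pi$.

We call an elliptic curve $E/K$ \emph{modular} if there is a cuspidal representation of $\GL_2(\A_K)$ with the same local parameters at every place. This representation is tempered. If $E$ is ordinary above $p$, it has a $p$-adic $L$-function \cite{Har87,Dep16} (see also \cite{BW19}). This is a measure $\mu_E$ on the Galois group $\mathcal G$ of the maximal abelian extension of $K$ unramified outside $p\infty$. Its \emph{branches} are the images on $\Gamma$ of the measures $\eta\mu_E$, where $\eta$ is a finite order character of $\mathcal G$.

\begin{cor}\label{cor:elliptic}
Let $K$ be as in Theorem \ref{thm:main}. Let $E/K$ be a modular elliptic curve with good ordinary or multiplicative reduction at every prime above $p$.
\begin{enumerate}
\item[(i)] Every branch of the $p$-adic $L$-function of $E$ is nonzero.
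\item[(ii)] There are $\gamma_1,\dots,\gamma_t\in\Gamma\setminus\{1\}$ such that $L(E,\chi,1)\neq0$ for every character $\chi$ of $\Gamma$ with $\chi(\gamma_i)\ne1$ for all $i$.
\item[(iii)] The analytic rank of $E$ is bounded in the layers of every $\Z_p$-extension of $K$ on which each $\gamma_i$ acts nontrivially. If $K$ is cubic, this covers all but finitely many $\Z_p$-extensions.
\end{enumerate}
\end{cor}

Theorem \ref{thm:main} is deduced from two first moment estimates. In Section \ref{sec:family} we define a set $\cF_k$ of $\asymp p^{kd}$ characters of $\Gamma$, all of conductor $p^k\fD^{-1}$. It is a coset of a group of characters and contains a cyclotomic character. Write $\lambda(\fa)$ for the Dirichlet coefficients of $L(s,\pi)$, and $\fl$ for prime ideals.

\begin{thm}\label{thm:moment}
Let $K$ be a number field and let $m\ge2$ satisfy $mn\le3d$. Let $\pi$ be a tempered unitary cuspidal representation of $\GL_m(\A_K)$. Suppose that for some $0<c_0\le1$ and all $z\ge3$,
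\begin{equation}\label{eq:H}
\sum_{\N\fl\le z}\frac{(|\lambda(\fl)|^2-1)^2}{\N\fl}\ge c_0\log\log z-O(1).
\end{equation}
Then
\[
\frac1{|\cF_k|}\sum_{\chi\in\cF_k}L(\tfrac12,\pi\otimes\chi)=1+O\big(k^{-c_0/400}\big).
\]
\end{thm}

For $m=2$, condition \eqref{eq:H} always holds with $c_0=1$ (Lemma \ref{lem:H}). In the quartic case we obtain a power saving, and no temperedness is required.

\begin{thm}\label{thm:quartic}
Let $K$ be a totally imaginary quartic field and let $\pi$ be any unitary cuspidal representation of $\GL_2(\A_K)$. With $q=p^k$, we have
\[
\frac1{|\cF_k|}\sum_{\chi\in\cF_k}L(\tfrac12,\pi\otimes\chi)=1+O_\eps\big(q^{-1/32+\eps}\big).
\]
\end{thm}

Theorem \ref{thm:moment} also applies with $m=3$. For twists of $p$-power conductor of tempered representations of $\GL_3$ over $\Q$, the usual first moment argument gives nonvanishing at points with $\Re s>\frac12$ (see \cite{LRS95,Nas16}). For adjoint lifts we reach the centre.

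\begin{cor}\label{cor:adjoint}
Let $K$ be $\Q$ or an imaginary quadratic field. Let $\sigma$ be a tempered non-dihedral unitary cuspidal representation of $\GL_2(\A_K)$, and let $\eta$ be a unitary Hecke character. Then $L(\frac12,\Ad\sigma\otimes\eta\chi)\neq0$ for infinitely many characters $\chi$ of $\Gamma$.
\end{cor}

We briefly describe the proof. Put $q=p^k$. The $L$-functions have conductor about $q^{mn}$, while the units cut the family down to about $q^d$ characters. As in \cite{Roh84b,LRS95}, we use an unbalanced approximate functional equation. Averaging confines the first sum to a subgroup of $\Gamma$ of index about $q^d$. In the dual sum one would expect to meet sums of Kloosterman sums over the units. We avoid these by observing that the root number transforms by a character under a group of about $q^{d/2}$ twists. This confines the dual sum to cosets of index about $q^{d/2}$.

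Bounding both sums trivially then allows lengths just below $q^{2d}$ and $q^d$, which suffices if $mn<3d$. The cubic and sextic fields, and the case $m=3$, require the endpoint $mn=3d$. There we gain a small power of $\log q$ from the fact that $|\lambda(\fl)|$ is less than $1$ on average. This source of saving goes back to Elliott, Moreno and Shahidi \cite{EMS84}, and was combined with a sieve by Holowinsky \cite{Hol10}.

\begin{rem}
For $m=2$ and $d=r_2+1$, the condition $mn\le 3d$ reads $2r_1+r_2\le3$. Our method therefore says nothing about real quadratic fields, for example. Nor does it show that the cyclotomic $\Z_p$-extension is among those covered by Corollary \ref{cor:elliptic}(iii).
\end{rem}

\section{Preliminaries}

\subsection{Notation}

The field $K$, the prime $p$ and the unitary cuspidal representation $\pi$ of $\GL_m(\A_K)$ are fixed, and implied constants may depend on them and on $\eps$. We always assume that $m\ge2$ and $mn\le 3d$. Put $r=n-d$. Then
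\begin{equation}\label{eq:ranks}
m\in\{2,3\},\qquad d\ge 2n/3,\qquad r\le n/3,\qquad d-r\ge1 .
\end{equation}
The letters $\fa,\fb,\fd,\fl$ denote integral ideals prime to $p$, with $\fl$ prime. We write $\tau$ for the divisor function on ideals.

Let $\co$ be the ring of integers of $K$, and put $K_p=K\otimes\Q_p$, $\co_p=\co\otimes\Z_p$ and $U_j=1+p^j\co_p$. We also regard $\fD$ as an ideal of $\co_p$. Let $\psi_p$ be the $p$-component of the standard additive character of $\A_\Q/\Q$, and put $\psi=\psi_p\circ\Tr_{K_p/\Q_p}$. The dual of $\co_p$ with respect to $\psi$ is $\fD^{-1}$.

The reciprocity map $\A_K^\times/K^\times\to\Gamma$ is trivial at the archimedean places and on the local units away from $p$. Let $\rho$ be its restriction to $K_p^\times$, and let $[\fa]\in\Gamma$ be the image of $\fa$. Thus $\chi(\fa)=\chi([\fa])$, and
\begin{equation}\label{eq:principal}
[(\alpha)]=\rho(\alpha)^{-1}\qquad(\alpha\in\co\text{ prime to }p).
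\end{equation}

For $j\ge2$, put $\Gamma_j=\rho(U_j)$. Let $\cX_j$ be the character group of $\Gamma/\Gamma_j$, and let $H_j$ be the kernel of the map $(\co/p^j)^\times\to\Gamma/\Gamma_j$ induced by $\rho$. Since the class number is finite, $\rho(\co_p^\times)$ and $\Gamma_2$ are open in $\Gamma$. The logarithm shows that $U_{j+1}=U_j^p$, so $[\Gamma_j:\Gamma_{j+1}]=p^d$. Hence
\begin{equation}\label{eq:sizes}
|\cX_j|\asymp p^{jd},\qquad |H_j|\asymp p^{jr}.
\end{equation}

Fix $c\ge1$ with $p^c\fD^{-1}\subset p\co_p$. Throughout, $k$ is sufficiently large and
\[
q=p^k,\qquad h=\lfloor k/2\rfloor,\qquad g=h-c .
\]
In particular $p^g\asymp p^h\asymp q^{1/2}$.

\subsection{The family}\label{sec:family}

Let $\Q_\infty$ be the $\Z_p$-extension of $\Q$. If $\theta$ is a character of $\Gal(\Q_\infty/\Q)$ of conductor dividing $p^j$, then $\theta\circ\N_{K/\Q}\in\cX_j$. Choose such a $\theta$ of conductor exactly $q$, and define
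\[
\chi_k=\theta\circ\N_{K/\Q},\qquad \cF_k=\chi_k\cX_{k-c}\subset\cX_k .
\]
We write $\E_\chi$ for the average over $\chi\in\cF_k$.

\begin{lem}\label{lem:ell}
There is a homomorphism $\chi\mapsto\ell_\chi$ from $\cX_k$ to $\fD^{-1}/p^h\fD^{-1}$, with kernel $\cX_{k-h}$, such that
\begin{equation}\label{eq:ell}
\chi(\rho(1+x))=\psi(\ell_\chi x/q)\qquad(x\in p^{k-h}\co_p).
\end{equation}
If $\chi\in\cF_k$, then the representatives of $\ell_\chi$ are units and lie in one coset of $U_g$, and $\chi$ has conductor $q\fD^{-1}$.
\end{lem}

\begin{proof}
Since $2(k-h)\ge k$, the left side of \eqref{eq:ell} is an additive character of $p^{k-h}\co_p/p^k\co_p$. The first assertion follows by duality.

For $x\in p^{k-h}\co_p$ we have $\N_{K_p/\Q_p}(1+x)\equiv1+\Tr x \pmod q$. As $\theta$ is primitive, $\ell_{\chi_k}$ is represented by an element of $\Z_p^\times$. For $\xi\in\cX_{k-c}$ we have $\ell_\xi\in p^c\fD^{-1}\subset p\co_p$. So $\ell_\chi$ is represented by a unit when $\chi\in\cF_k$, and it is determined modulo $p^h\fD^{-1}\subset p^g\co_p$.

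Finally, let $\fp\mid p$ and $\fp^i\co_\fp\subset p^{k-h}\co_\fp$. By \eqref{eq:ell}, $\chi_\fp$ is trivial on $1+\fp^i\co_\fp$ exactly when $\fp^i\co_\fp\subset q\fD^{-1}\co_\fp$. Since $q\fD^{-1}\subset p^{k-h+1}\co_p$, this determines the conductor.
\end{proof}

\subsection{Approximate functional equation}

Let $\omega$ be the central character of $\pi$. By Jacquet and Shalika \cite{JS85}, every sufficiently ramified character $\nu$ of $K_\fp^\times$ satisfies
\begin{equation}\label{eq:stability}
L(s,\pi_\fp\otimes\nu)=1,\qquad
\epsilon(s,\pi_\fp\otimes\nu,\psi)=\epsilon(s,\omega_\fp\nu,\psi)\,\epsilon(s,\nu,\psi)^{m-1}.
\end{equation}
Hence, for $\chi\in\cF_k$,
\[
L(s,\pi\otimes\chi)=\sum_{(\fa,p)=1}\frac{\lambda(\fa)\chi(\fa)}{\N\fa^s}\qquad(\Re s>1).
\]
The function $\Lambda(s,\pi\otimes\chi)=C^{s/2}L(s,\pi_\infty)L(s,\pi\otimes\chi)$ is entire and bounded in vertical strips, and
\[
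\Lambda(s,\pi\otimes\chi)=W(\chi)\Lambda(1-s,\tilde\pi\otimes\overline\chi),\qquad |W(\chi)|=1 .
\]
By Lemma \ref{lem:ell} and \eqref{eq:stability}, the number $C$ is the same for all $\chi\in\cF_k$, and $C\asymp q^{mn}$.

We use the bounds towards the Ramanujan conjecture of Blomer and Brumley \cite{BB11}. They hold at every place of $K$, with exponent $7/64$ for $m=2$ and $5/14$ for $m=3$.

\begin{lem}\label{lem:afe}
There are functions $V_1,V_2$, depending only on $\pi_\infty$, with $V_i(x)\ll(1+x)^{-2}$ and $V_1(x)=1+O(x^{1/10})$, for which the following holds. If $Z_1,Z_2>0$, $Z_1Z_2=C$ and $\chi\in\cF_k$, then
\[
L(\tfrac12,\pi\otimes\chi)=\sum_{\fa}\frac{\lambda(\fa)\chi(\fa)}{\sqrt{\N\fa}}V_1\Big(\frac{\N\fa}{Z_1}\Big)
+W(\chi)\sum_{\fa}\frac{\overline{\lambda(\fa)\chi(\fa)}}{\sqrt{\N\fa}}V_2\Big(\frac{\N\fa}{Z_2}\Big).
\]
\end{lem}

\begin{proof}
Put
\[
V_1(x)=\frac1{2\pi i}\int_{(2)}\frac{L(\frac12+u,\pi_\infty)}{L(\frac12,\pi_\infty)}e^{u^2}x^{-u}\frac{du}u ,
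\]
and define $V_2$ in the same way with $\tilde\pi_\infty$ in the numerator. The gamma factors have no poles in $\Re u>-1/7$. The bounds follow by integrating on $\Re u=2$ or on $\Re u=-1/10$. For the identity, integrate $\Lambda(\frac12+u,\pi\otimes\chi)(Z_1/\sqrt C)^ue^{u^2}/u$ on $\Re u=2$, move to $\Re u=-2$, and apply the functional equation.
\end{proof}

\subsection{Character averages}

By orthogonality,
\begin{equation}\label{eq:orth}
\E_\chi[\chi(\fa)]=0\quad\text{unless }[\fa]\in\Gamma_{k-c}.
\end{equation}
For the root numbers we need a form of Deligne's twisting formula \cite{Del73}. We include its short proof.

\begin{lem}\label{lem:twist}
There is $\gamma_0\in\Gamma$, depending on $k$, such that for all $\chi\in\cF_k$ and $\xi\in\cX_g$,
\[
W(\chi\xi)=\xi(\gamma_\chi)W(\chi),\qquad\text{where }\ \gamma_\chi=\gamma_0\,\rho(\ell_\chi)^{-m}\in\Gamma/\Gamma_g .
\]
\end{lem}

\begin{proof}
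Let $\ell\in\co_p^\times$ represent $\ell_\chi$. Let $\nu$ be any unitary character of $K_p^\times$ with $\nu(1+x)=\psi(\ell x/q)$ for $x\in p^{k-h}\co_p$. As in Lemma \ref{lem:ell}, it has conductor $q\fD^{-1}$. Its root number is therefore the Gauss integral \cite[\S3.2]{Tat79}
\[
\epsilon(\nu):=\prod_{\fp\mid p}\epsilon(\tfrac12,\nu_\fp,\psi)=q^{-n/2}\int_{q^{-1}\co_p^\times}\nu^{-1}(t)\psi(t)\,dt ,
\]
where $dt$ is the self-dual measure. For $x\in p^{k-h}\co_p$, replacing $t$ by $t(1+x)$ multiplies the integrand by $\psi((t-\ell/q)x)$. Averaging over $x$, we may restrict the integral to
\[
qt\in\ell+p^h\fD^{-1}\subset\ell U_g .
\]
The same applies to $\nu\cdot(\xi\circ\rho)$, and $\xi\circ\rho$ is constant on the restricted domain. Hence
\[
\epsilon\big(\nu\cdot(\xi\circ\rho)\big)=\xi(\rho(q/\ell))\,\epsilon(\nu).
\]

We apply this with $\nu=\chi\circ\rho$ and with $\nu=\omega|_{K_p^\times}\cdot(\chi\circ\rho)$. The second choice is allowed because $\omega$ is trivial on $U_{k-h}$. By \eqref{eq:stability}, the places above $p$ contribute $\xi(\rho(q/\ell))^m$ to $W(\chi\xi)/W(\chi)$. At the archimedean places $\xi$ is trivial. At a finite place $\fl\nmid p$, both $\chi$ and $\xi$ are unramified, and the contribution is $\xi(\fl)^{e_\fl}$. Here $e_\fl$ depends only on $\pi$ and $K$, and vanishes for almost all $\fl$. So we may take $\gamma_0=\rho(q)^m\prod_\fl[\fl]^{e_\fl}$.
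\end{proof}

For $\gamma\in\Gamma/\Gamma_g$, let $\kappa(\gamma)$ be the proportion of $\chi\in\cF_k$ with $\gamma_\chi=\gamma$. We write $\kappa(\fa)$ for $\kappa([\fa]\Gamma_g)$.

\begin{lem}\label{lem:kappa}
We have
\[
\big|\E_\chi[W(\chi)\overline\chi(\fa)]\big|\le\kappa(\fa),\qquad
\sum_{\gamma\in\Gamma/\Gamma_g}\kappa(\gamma)=1,\qquad
\max_\gamma\kappa(\gamma)\ll q^{-(d-r)/2}.
\]
\end{lem}

\begin{proof}
The family $\cF_k$ is stable under multiplication by $\cX_g$. By Lemma \ref{lem:twist},
\[
\E_\chi[W(\chi)\overline\chi(\fa)]
=\E_\chi\bigg[W(\chi)\overline\chi(\fa)\frac1{|\cX_g|}\sum_{\xi\in\cX_g}\xi\big(\gamma_\chi[\fa]^{-1}\big)\bigg],
\]
which gives the first assertion. The second is clear.

For the third, note that $\Gamma/\Gamma_g$ is generated by $d$ elements, so each of its elements has at most $m^d$ roots of order $m$. The equation $\gamma_\chi=\gamma$ therefore confines $\ell_\chi\bmod p^g$ to at most $m^d$ cosets of $H_g$. By \eqref{eq:sizes}, and since $h-g$ is fixed, this leaves $O(q^{r/2})$ values of $\ell_\chi$ modulo $p^h\fD^{-1}$. By Lemma \ref{lem:ell}, each value is taken by at most $|\cX_{k-h}|\ll q^{-d/2}|\cF_k|$ characters.
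\end{proof}

Combining \eqref{eq:orth} with Lemmas \ref{lem:afe} and \ref{lem:kappa}, we obtain
\begin{equation}\label{eq:master}
\E_\chi\big[L(\tfrac12,\pi\otimes\chi)\big]=1+O\big(Z_1^{-1/10}+\mathcal E^++\mathcal E^-\big),
\end{equation}
where
\[
\mathcal E^+=\sum_{\substack{\fa\neq\co\\ [\fa]\in\Gamma_{k-c}}}\frac{|\lambda(\fa)|}{\sqrt{\N\fa}}\Big(1+\frac{\N\fa}{Z_1}\Big)^{-2},\qquad
\mathcal E^-=\sum_{\fa}\frac{|\lambda(\fa)|\kappa(\fa)}{\sqrt{\N\fa}}\Big(1+\frac{\N\fa}{Z_2}\Big)^{-2}.
\]

\subsection{Ideals in a coset and Ridout's theorem}\label{sec:count}

For $x\ge1$, $j\ge2$ and $\gamma\in\Gamma/\Gamma_j$, put
\[
\mathcal A_j(x;\gamma)=\{\fa:\ \N\fa\le x,\ [\fa]\in\gamma\}.
\]
Fix a Euclidean norm $\|\cdot\|$ on $K\otimes\mathbb R$, and a set of integral ideals $\fb$, prime to $p$, representing the ideal classes. By Dirichlet's unit theorem, a principal fractional ideal of norm $y$ has a generator whose conjugates all have size $\asymp y^{1/n}$. So there is a constant $c_1\ge1$ such that each $\fa\in\mathcal A_j(x;\gamma)$ can be written as
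\begin{equation}\label{eq:param}
\fa=\alpha\fb^{-1},\qquad \alpha\in\fb,\qquad\|\alpha\|\le Y:=c_1x^{1/n},
\end{equation}
with $\fb$ one of the representatives. By \eqref{eq:principal}, for each $2\le i\le j$ the class of $\alpha$ modulo $p^i$ lies in one coset of $H_i$, determined by $\fb$ and $\gamma$.

\begin{lem}\label{lem:count}
Uniformly in $x$, $j$ and $\gamma$, we have $|\mathcal A_j(x;\gamma)|\ll xp^{-jd}+x^{r/n}$.
\end{lem}

\begin{proof}
By \eqref{eq:sizes} and \eqref{eq:param}, the count is $\ll p^{ir}(1+Y/p^i)^n$ for every $2\le i\le j$. If $Y\ge p^j$, take $i=j$. Otherwise take the least $i\ge2$ with $p^i\ge Y$, which gives $O(Y^r)$.
\end{proof}

We also need to know that $\mathcal E^+$ contains no small ideals. The use of Ridout's theorem for such a purpose is due to Rohrlich \cite{Roh84a}; see also \cite{KMN16}.

\begin{lem}\label{lem:ridout}
If $\fa\neq\co$ and $[\fa]\in\Gamma_{k-c}$, then $\N\fa\gg q^{1-\eps}$.
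\end{lem}

\begin{proof}
Every character of $\Gal(\Q_\infty/\Q)$ of conductor dividing $p^{k-c}$ is trivial on the integer $a=\N\fa\ge2$. Hence $a\equiv\zeta\pmod{p^{k-c}}$ for one of the finitely many roots of unity $\zeta\in\Z_p$. If $\zeta=\pm1$, then $a\ge p^{k-c}-1$.

Otherwise we use Ridout's theorem (\cite{Rid58}, \cite[Theorem 6.2.3]{BG06}). For algebraic $\beta_\infty\in\mathbb R$ and $\beta_p\in\Q_p$, it says that only finitely many $y\in\Q$ satisfy
\[
\min(1,|y-\beta_\infty|)\min(1,|y-\beta_p|_p)\le H(y)^{-2-\eps},
\]
where $H$ is the height. Taking $y=1/a$, $\beta_\infty=0$ and $\beta_p=1/\zeta$, we get $|a-\zeta|_p\gg a^{-1-\eps}$. The lemma follows.
\end{proof}

\subsection{Hecke eigenvalues}

Let $\Pi$ be an isobaric sum of unitary cuspidal representations. By Rankin--Selberg theory \cite{JS81,Sha81}, the series $\sum_\fl|\lambda_\Pi(\fl)|^2\N\fl^{-s}$ converges for $s>1$. Moreover, the partial $L$-function of $\Pi\times\tilde\Pi$ has a pole at $s=1$ of some order $e\ge1$, with $e=1$ if $\Pi$ is cuspidal. If the Satake parameters of $\Pi$ have modulus $1$, then taking logarithms at $s=1+1/\log z$ gives
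\begin{equation}\label{eq:mertens}
\sum_{\N\fl\le z}\frac{|\lambda_\Pi(\fl)|^2}{\N\fl}=e\log\log z+O(1).
\end{equation}
For a unitary cuspidal representation $\sigma$ of $\GL_2(\A_K)$, the lifts $\Ad\sigma$, $\Sym^3\sigma$ and $\Sym^4\sigma$ are isobaric sums of unitary cuspidal representations \cite{GJ78,KS02a,Kim03,KS02b}.

\begin{lem}\label{lem:H}
Condition \eqref{eq:H} holds with $c_0=1$ if $m=2$ and $\pi$ is tempered. It holds with $c_0=1/4$ if $\pi=\Ad\sigma\otimes\eta$ is as in Corollary \ref{cor:adjoint}.
\end{lem}

\begin{proof}
We may ignore the ramified primes. In the first case $|\lambda(\fl)|^2-1=\lambda_{\Ad\pi}(\fl)$, and we apply \eqref{eq:mertens} to $\Ad\pi$. In the second case put $y=|\lambda_\sigma(\fl)|^2-1\in[-1,3]$, so that $|\lambda(\fl)|^2=y^2$. Then
\[
|\lambda_{\Sym^3\sigma}(\fl)|^2=(y+1)(y-1)^2\le2|y^2-1|\le\tfrac12+2(y^2-1)^2,
\]
and we apply \eqref{eq:mertens} to $\Sym^3\sigma$.
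\end{proof}

\begin{lem}\label{lem:eighth}
If $m=2$, then $\sum_{\N\fa\le x}|\lambda(\fa)|^8\ll x^{1+\eps}$, whether or not $\pi$ is tempered.
\end{lem}

\begin{proof}
Let $R_\fl$ be the maximum of $1$ and the moduli of the local parameters of $\pi$ at $\fl$. Then $|\lambda(\fl^i)|\le(i+1)R_\fl^i$ and $R_\fl^8\le\N\fl^{7/8}$. So for $s>1$, the Euler factor of $\sum|\lambda(\fa)|^8\N\fa^{-s}$ at $\fl$ is $1+O(R_\fl^8\N\fl^{-s})$. At an unramified prime the product of the two parameters has modulus $1$, and hence $R_\fl^8\ll1+|\lambda_{\Sym^4\pi}(\fl)|^2$. The Euler product therefore converges for every $s>1$.
\end{proof}

\section{Proof of Theorem \ref{thm:moment}}

In this section $\pi$ is tempered and satisfies \eqref{eq:H}. In particular $|\lambda(\fa)|\le\tau(\fa)^2\ll\N\fa^\eps$. Put $\delta=c_0/400$. Both error terms in \eqref{eq:master} are controlled by the following estimate.

\begin{prop}\label{prop:sieve}
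Uniformly in $x\ge1$, $j\ge2$ and $\gamma\in\Gamma/\Gamma_j$,
\[
\sum_{\fa\in\mathcal A_j(x;\gamma)}|\lambda(\fa)|\ll\frac{x}{p^{jd}(\log2x)^{\delta}}+x^{2/5}.
\]
\end{prop}

We deduce the theorem first, and prove the proposition afterwards.

\subsection{Choice of parameters and proof of Theorem \ref{thm:moment}}

Take $Z_1=q^{2d}$. Since $mn\le3d$, we have $Z_2=C/Z_1\ll q^d$. In the sums below, $x$ runs over powers of $2$.

By Lemma \ref{lem:ridout}, every ideal in $\mathcal E^+$ has norm greater than $q^{1/2}$. Proposition \ref{prop:sieve} with $j=k-c$ gives
\[
\mathcal E^+\ll\sum_{x\ge q^{1/2}}\Big(1+\frac x{q^{2d}}\Big)^{-2}\Big(\frac{x^{1/2}}{q^d(\log x)^\delta}+x^{-1/10}\Big)\ll(\log q)^{-\delta}.
\]

By Lemma \ref{lem:kappa} and \eqref{eq:ranks}, we have $\kappa(\fa)\ll q^{-1/2}$. So the ideals of norm at most $q^{1/2}$ contribute $O(q^{-1/4+\eps})$ to $\mathcal E^-$. For the others we use Proposition \ref{prop:sieve} with $j=g$. As $\kappa$ has total mass $1$,
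\[
\sum_{\N\fa\le x}|\lambda(\fa)|\kappa(\fa)=\sum_{\gamma\in\Gamma/\Gamma_g}\kappa(\gamma)\sum_{\fa\in\mathcal A_g(x;\gamma)}|\lambda(\fa)|
\ll\frac x{q^{d/2}(\log2x)^\delta}+x^{2/5}.
\]
Therefore
\[
\mathcal E^-\ll q^{-1/4+\eps}+\sum_{x\ge q^{1/2}}\Big(1+\frac x{q^{d}}\Big)^{-2}\Big(\frac{x^{1/2}}{q^{d/2}(\log x)^\delta}+x^{-1/10}\Big)\ll(\log q)^{-\delta}.
\]
Since $\log q\asymp k$, the theorem follows from \eqref{eq:master}. \qed

\subsection{Proof of Proposition \ref{prop:sieve}}

We may assume that $x$ is large. If $p^{jn}>x^{19/20}$, then Lemma \ref{lem:count} and \eqref{eq:ranks} give $|\mathcal A_j(x;\gamma)|\ll x^{11/30}$, and the sum is $O(x^{2/5})$. So assume that $p^{jn}\le x^{19/20}$. What follows is a weak form of Shiu's theorem \cite{Shi80} for ideals.

Fix a representative $\fb$ and a class $a\in(\co/p^j)^\times$. With $Y$ as in \eqref{eq:param}, put
\[
\mathcal B=\{\alpha\in\fb:\ \|\alpha\|\le Y,\ \alpha\equiv a\ (\mathrm{mod}\ p^j)\},\qquad T=Y/p^j,\qquad D=x^{1/(40n)}.
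\]
Then $T\ge D^2$. For $\alpha\in\mathcal B$, the ideal $\fa=\alpha\fb^{-1}$ is integral, prime to $p$, and of norm $O(x)$.

Let $\N\fd\le D$. The $\alpha\in\mathcal B$ with $\fd\mid\fa$ are the points of a coset of the lattice $p^j\fb\fd$ in a ball of radius $Y$. We can write $\fb\fd=\beta\fb'$, where $\fb'$ is a representative and all conjugates of $\beta$ have size $\asymp\N\fd^{1/n}$. So this lattice has a fundamental domain of diameter $O(p^j\N\fd^{1/n})$. Comparing volumes, we get
\begin{equation}\label{eq:level}
\#\{\alpha\in\mathcal B:\fd\mid\fa\}=\frac B{\N\fd}+O(T^{n-1})=B\Big(\frac1{\N\fd}+O\Big(\frac1{D^2}\Big)\Big),
\end{equation}
where $B\asymp T^n$ does not depend on $\fd$.

For a function $F$ on ideals, write $\langle F(\fa)\rangle=B^{-1}\sum_{\alpha\in\mathcal B}F(\alpha\fb^{-1})$. By Section \ref{sec:count}, the set $\mathcal A_j(x;\gamma)$ is covered by $O(p^{jr})$ choices of $(\fb,a)$, and $p^{jr}B\asymp xp^{-jd}$. It therefore suffices to show that
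\begin{equation}\label{eq:goal}
\langle|\lambda(\fa)|\rangle\ll(\log x)^{-\delta}.
\end{equation}
Put $z=D^{1/(\log\log x)^2}$. Let $\mathcal S$ be the set of ideals prime to $p$ whose prime factors all have norm at most $z$. Factor $\fa=\fa_0\fa_1$, where $\fa_0$ is the largest divisor of $\fa$ in $\mathcal S$.

\smallskip
\emph{Step 1: divisor bounds.} We claim that for fixed $A\ge1$,
\begin{equation}\label{eq:divisor}
\langle\tau(\fa)^A\rangle\ll(\log x)^{O_A(1)},\qquad\langle\tau(\fa_1)^A\rangle\ll(\log\log x)^{O_A(1)}.
\end{equation}
We follow Landreau \cite{Lan89}. Let $R=40n+1$, and let $\mathfrak c$ be an ideal of norm at most $D^R$. It has at most $2R$ prime factors of norm greater than $D^{1/2}$, counted with multiplicity. Multiply its other prime factors together one at a time, starting a new block whenever the norm exceeds $D^{1/2}$. This produces at most $2R+1$ blocks, each of norm at most $D$. Since $\tau$ is submultiplicative, $\tau(\mathfrak c)\ll\tau(\fd)^{2R+1}$ for some $\fd\mid\mathfrak c$ with $\N\fd\le D$.

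Taking $\mathfrak c=\fa_1$ and using \eqref{eq:level}, we find that
\[
\langle\tau(\fa_1)^A\rangle\ll\sum_{\fd:\ \fl\mid\fd\Rightarrow z<\N\fl\le D}\frac{\tau(\fd)^{A(2R+1)}}{\N\fd}\ll\Big(\frac{\log D}{\log z}\Big)^{O_A(1)}.
\]
This is the second bound in \eqref{eq:divisor}. The first follows in the same way from $\mathfrak c=\fa$.

\smallskip
\emph{Step 2: large smooth divisors.} We apply Rankin's trick with exponent $1/\log z$. For fixed $A\ge0$, it gives
\begin{equation}\label{eq:rankin}
\sum_{\substack{\fd\in\mathcal S\\ \N\fd>D/z}}\frac{\tau(\fd)^A}{\N\fd}
\le\Big(\frac Dz\Big)^{-1/\log z}\prod_{\N\fl\le z}\Big(1+O_A\Big(\frac1{\N\fl}\Big)\Big)
\ll e^{-(\log\log x)^2/2}.
\end{equation}
If $\N\fa_0>D$, then $\fa$ has a divisor in $\mathcal S$ with norm in $(D/z,D]$. By \eqref{eq:level} and \eqref{eq:rankin}, this happens for $O(Be^{-(\log\log x)^2/2})$ elements of $\mathcal B$. The Cauchy--Schwarz inequality and \eqref{eq:divisor} then give
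\begin{equation}\label{eq:tail}
\langle\tau(\fa)^4\,\mathbf 1_{\N\fa_0>D}\rangle\ll(\log x)^{-1}.
\end{equation}

\smallskip
\emph{Step 3: the small primes.} Write $|\lambda|^{3/2}=1*f$. Then $f$ is multiplicative, $|f|\le\tau^3$, and $f(\fl)=|\lambda(\fl)|^{3/2}-1$. We expand $|\lambda(\fa_0)|^{3/2}=\sum_{\fd\mid\fa_0}f(\fd)$. The terms with $\N\fd>D$ are bounded by \eqref{eq:tail}. We evaluate the others by \eqref{eq:level}, with total error $O(D^{-1+\eps})$, and complete the sum by \eqref{eq:rankin}. This gives
\[
\langle|\lambda(\fa_0)|^{3/2}\rangle=\sum_{\fd\in\mathcal S}\frac{f(\fd)}{\N\fd}+O\Big(\frac1{\log x}\Big)
\ll\exp\bigg(\sum_{\N\fl\le z}\frac{|\lambda(\fl)|^{3/2}-1}{\N\fl}\bigg)+\frac1{\log x}.
\]
The second derivative of $t^{3/4}$ is at most $-3/256$ on $(0,9]$, so
\[
t^{3/4}-1\le\tfrac34(t-1)-\tfrac1{200}(t-1)^2\qquad(0\le t\le9).
\]
Take $t=|\lambda(\fl)|^2$. Since $\pi$ is cuspidal, the linear terms contribute $O(1)$ by \eqref{eq:mertens}. By \eqref{eq:H}, we conclude that
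\begin{equation}\label{eq:small}
\langle|\lambda(\fa_0)|^{3/2}\rangle\ll(\log z)^{-c_0/200}.
\end{equation}

\smallskip
Finally, $\log z\asymp\log x/(\log\log x)^2$. H\"older's inequality, \eqref{eq:divisor} and \eqref{eq:small} give
\[
\langle|\lambda(\fa)|\rangle\le\langle|\lambda(\fa_0)|^{3/2}\rangle^{2/3}\langle\tau(\fa_1)^6\rangle^{1/3}
\ll(\log x)^{-c_0/300}(\log\log x)^{O(1)} .
\]
This implies \eqref{eq:goal}. \qed

\section{Proof of Theorem \ref{thm:quartic}}

Here $m=2$ and $n=4$. The unit group has rank one, and its closure in $\co_p^\times$ is infinite, so $r=1$ and $d=3$. Also $C\asymp q^8$. We split $\mathcal E^\pm$ into ranges $x/2<\N\fa\le x$, where $x$ is a power of $2$.

In $\mathcal E^+$, only $x\gg q^{1-\eps}$ occurs, by Lemma \ref{lem:ridout}. By Lemma \ref{lem:count}, each range contains $O(xq^{-3}+x^{1/4})$ ideals. If $x\le q^4$, we use the bound $|\lambda(\fa)|\ll\N\fa^{7/64+\eps}$, and the range contributes
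\[
\ll x^{1/4+7/64-1/2+\eps}=x^{-9/64+\eps}.
\]
If $x>q^4$, we use H\"older's inequality and Lemma \ref{lem:eighth}. The range then contributes
\[
\ll x^{-1/2}\Big(\frac x{q^3}\Big)^{7/8}x^{1/8+\eps}\Big(1+\frac x{Z_1}\Big)^{-2}.
\]
Summing over $x$, we obtain
\begin{equation}\label{eq:plus}
\mathcal E^+\ll q^{-9/64+\eps}+Z_1^{1/2+\eps}q^{-21/8}.
\end{equation}

For $\mathcal E^-$, Lemma \ref{lem:kappa} gives $\kappa(\fa)\ll q^{-1}$, and Lemma \ref{lem:count} gives
\[
\sum_{\N\fa\le x}\kappa(\fa)=\sum_{\gamma}\kappa(\gamma)\,|\mathcal A_g(x;\gamma)|\ll xq^{-3/2}+x^{1/4}.
\]
By H\"older's inequality and Lemma \ref{lem:eighth},
\begin{align*}
\sum_{\N\fa\le x}|\lambda(\fa)|\kappa(\fa)
&\ll\bigg(\sum_{\N\fa\le x}\kappa(\fa)\bigg)^{7/8}\bigg(\frac1q\sum_{\N\fa\le x}|\lambda(\fa)|^8\bigg)^{1/8}\\
&\ll x^{1+\eps}q^{-23/16}+x^{11/32+\eps}q^{-1/8}.
\end{align*}
Hence
\begin{equation}\label{eq:minus}
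\mathcal E^-\ll Z_2^{1/2+\eps}q^{-23/16}+q^{-1/8}.
\end{equation}

Choose $Z_1=q^{83/16}$, so that $Z_2\asymp q^{45/16}$. Then both \eqref{eq:plus} and \eqref{eq:minus} are $O(q^{-1/32+\eps})$, and the theorem follows from \eqref{eq:master}. \qed

\section{Proofs of Theorem \ref{thm:main} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a complex cubic field we have $n=3$ and $d=2$. For a totally imaginary sextic field we have $n=6$ and $d\ge4$. In both cases $2n\le3d$, and Theorem \ref{thm:moment} applies by Lemma \ref{lem:H}. In the quartic case we use Theorem \ref{thm:quartic}. So the mean of $L(\frac12,\pi\otimes\chi)$ over $\cF_k$ tends to $1$, and for large $k$ some term is nonzero. Lemma \ref{lem:ell} gives the conductor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adjoint}]
Here $d=n$, so $m=3$ is allowed. The representation $\Ad\sigma\otimes\eta$ is cuspidal \cite{GJ78} and tempered. Apply Theorem \ref{thm:moment} and Lemma \ref{lem:H}.
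\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
Let $\pi$ be attached to $E$, so that $L(E,\varphi,1)=L(\frac12,\pi\otimes\varphi)$. The measure $\mu_E$ of \cite{Dep16} is bounded, with values in a finite-dimensional vector space over a finite extension of $\Q_p$. For a finite order character $\varphi$ of $\mathcal G$, the interpolation formula identifies $\int\varphi\,d\mu_E$ with the product of $L(E,\varphi,1)$, a Gauss sum, and local factors at the primes above $p$. These factors are nonzero where $\varphi$ is ramified. Thus
\begin{equation}\label{eq:interp}
\int_{\mathcal G}\varphi\,d\mu_E\neq0\ \Longrightarrow\ L(E,\varphi,1)\neq0,
\end{equation}
and the converse holds if $\varphi$ is ramified at every prime above $p$.

Given $\eta$, apply Theorem \ref{thm:main} to $\pi\otimes\eta$. For large $k$ we obtain a character $\chi$ of $\Gamma$ such that $L(E,\eta\chi,1)\neq0$ and $\eta\chi$ is ramified at every prime above $p$. Then $\int\eta\chi\,d\mu_E\ne0$, which proves (i).

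Now take $\eta=1$. After scaling, a nonzero coordinate of this branch is a nonzero element $F\in\co'[[\Gamma]]$, where $\co'$ is the ring of integers of a finite extension of $\Q_p$. By Monsky's theorem \cite[Theorem 2.6]{Mon81}, the characters $\chi$ with $\chi(F)=0$ lie in finitely many sets of the form $\{\chi:\chi(\gamma)=\zeta\}$, where $\gamma\ne1$ and $\zeta$ is a $p$-power root of unity. Since $\Gamma$ is torsion-free, we may replace each $\gamma$ by a power and assume that $\zeta=1$. Together with \eqref{eq:interp}, this proves (ii).

Let $K_\infty/K$ be a $\Z_p$-extension on which each $\gamma_i$ acts nontrivially. Each $\gamma_i$ then generates an open subgroup of $\Gal(K_\infty/K)$. By (ii), only finitely many characters $\chi$ of this group have $L(E,\chi,1)=0$. The $L$-function of $E$ over a layer is the product of the $L(E,\chi,s)$ over the characters of that layer, so its order of vanishing at $s=1$ is bounded. If $K$ is cubic, then $\Gamma\cong\Z_p^2$, and each $\gamma_i$ acts trivially on exactly one $\Z_p$-extension. This proves (iii).
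\end{proof}

\end{document}
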